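\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\Alt}{{\textstyle\bigwedge}}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
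\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}

\begin{document}

\title[The Hodge conjecture for powers of hypergeometric K3 surfaces]{The Hodge conjecture for powers of hypergeometric K3 surfaces of small Picard number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the determinant of the transcendental lattice is algebraic for K3 surfaces given by a nondegenerate equation with five monomials. For each $1\le\rho\le15$, this yields a pencil of K3 surfaces whose very general member has Picard number $\rho$ and endomorphism field $\Q$, and satisfies the Hodge conjecture for all its powers. The proof shows that hypergeometric Chow motives are finite-dimensional, and it applies to hypersurfaces of any dimension.
\end{abstract}
\maketitle

\section*{Introduction}

\subsection{The determinant of the transcendental lattice}
Let $T(X)$ be the rational transcendental lattice of a complex projective K3 surface $X$, and let $E$ be its field of Hodge endomorphisms. For a CM field $E$, the Hodge conjecture for all powers of $X$ follows from \cite{buskin,huybrechts,mari}. For $E=\Q$, Varesco \cite{varesco} showed that it comes down to the algebraicity of one class, the determinant
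\[
\det T(X)\in T(X)^{\otimes r}\subseteq H^{2r}(X^r,\Q),\qquad r=\dim T(X).
\]
He proved the conjecture for the powers of the members of four-dimensional families of generic Picard number $16$ with $T\simeq U_\Q^2\oplus\langle a\rangle\oplus\langle b\rangle$, provided that their Kuga--Satake correspondence is algebraic. Floccari \cite{floccari} removed this hypothesis and treated every $X$ for which $T(X)$ embeds in some $U_\Q^3\oplus\langle -m\rangle$, see also \cite{floccarifu}. All these surfaces have Picard number at least $16$.

A proof for arbitrary K3 surfaces was announced in October 2026 \cite{openai} and withdrawn because of a sign error, see \cite{lekilisheridan}. As we recall it, another manuscript of that collection treats a locus of generic Picard number $14$; we have not checked it, and we use nothing from the collection. We know of no K3 surface in the literature with $E=\Q$ and Picard number at most $13$ for which $\det T(X)$ has been shown to be algebraic.

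\subsection{The main theorem}
We construct the determinant directly, without an abelian variety, and reach Picard number one. Let $f=\sum_{i=1}^l a_ix^{m_i}$ be a Laurent polynomial with distinct exponent vectors $m_i$ and nonzero coefficients $a_i$. Its \emph{relations} are the vectors $\gamma\in\Z^l$ with $\sum\gamma_i=0$ and $\sum\gamma_im_i=0$. We call $f$ \emph{hypergeometric} if it has no nonzero relation, or if its relations are generated by one vector $\gamma$ and
\[
t(f)\coloneqq\prod_{\gamma_i\ne0}(a_i/\gamma_i)^{\gamma_i}\ne1 .
\]
For instance, a general linear combination of five monomials in three variables is hypergeometric as soon as the exponent vectors are not coplanar.

\begin{thm}[Theorem \ref{thm:K3}]\label{intro:K3}
Let $X$ be a projective K3 surface such that $T(X)$ is Hodge isometric to $T(X')$, where $X'$ is a K3 surface birational to the zero locus of a hypergeometric polynomial in $\Gm^3$. Then $\det T(X)$ is algebraic, and the Chow motive of $X$ is finite-dimensional. If $E$ is $\Q$ or a CM field, the Hodge conjecture holds for all powers of $X$.
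\end{thm}

Every Picard number below $16$ occurs with $E=\Q$.

\begin{thm}[Examples \ref{ex:klein} and \ref{ex:elliptic}]\label{intro:pencils}
Consider the pencils of K3 surfaces
\begin{align*}
&x_0^4+x_1^3x_2+x_2^3x_3+x_3^3x_1+\lambda x_0x_1^3=0, && \rho=1,\\
&y^2+xy=x^3+s^{11}+\lambda s^{\rho-1}, && 2\le\rho\le 11,\\
&y^2+xy=x^3+s^{7}+\lambda s^{\rho-9}, && 10\le\rho\le 15.
\end{align*}
Theorem \ref{intro:K3} applies to all but finitely many members of each. The very general member has Picard number $\rho$ and endomorphism field $\Q$, and the Hodge conjecture holds for all its powers.
\end{thm}

The method also applies where there is no Kuga--Satake variety.

\begin{thm}[Corollary \ref{cor:projective} and Example \ref{ex:klein}]\label{intro:hypersurfaces}
A smooth projective hypersurface with a hypergeometric equation has a finite-dimensional Chow motive. For every even $n\ge2$ and every $d\ge3$ with $(n,d)\ne(2,3)$, there is a pencil of such hypersurfaces of degree $d$ in $\p^{n+1}$ whose very general member has Hodge group $\mathrm{SO}(H^n_{\mathrm{prim}})$ and satisfies the Hodge conjecture for all its powers.
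\end{thm}

The first assertion proves Kimura's conjecture \cite{kimura} for all smooth members of the Dwork pencils. The surfaces of degree $d\geq5$ in the second have finite-dimensional motives which are not of abelian type. We know of no earlier example of this.

These results fall short of the conjecture for all K3 surfaces. Our families are curves in the moduli spaces, so they do not contain the four-dimensional families of \cite{varesco}. We prove nothing about the Kuga--Satake correspondence or about the algebraicity of real multiplication.

\subsection{Outline of the proof}
Up to motives built from curves, the motive of the zero locus of $f$ consists of stalks $H_t$ of hypergeometric motives $H$ on $\Gm$. For point counts and cohomology this is well known, see \cite{bcm,rrv}. The main step is Theorem \ref{thm:exterior}: if $H$ has rank $n$, then $\Alt^{n+1}H_t=0$ and $\Alt^nH_t$ is an explicit Jacobi motive.

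To prove it, we regard the variety defining $H$ as a space of $n$-periodic difference operators of order one. Then $H^{\boxtimes k}$ is computed on the space of factorizations of operators of order $k$, and these factorizations form open subsets of Springer fibres. As $H^{\boxtimes k}$ has only scalar endomorphisms, the Springer action of $\fS_k$ agrees up to sign with the permutation action, modulo rational equivalence. The sign part of the Springer action is supported on the operators with scalar monodromy $t$. There is one such operator of order $n$, and there is none of order $n+1$.

This geometry is an explicit form of the Hecke eigensheaves of Heinloth--Ng\^o--Yun \cite{hny} and Kamgarpour--Yi \cite{ky}, and the use of the Springer sheaf goes back to Laumon \cite{laumon}. The $\ell$-adic version of the determinant formula is due to Katz \cite[Sec.\ 8.12]{katz}. Our contribution is to obtain these statements for algebraic cycles.

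\section{Motives and determinants}\label{sec:motives}
This section fixes the motivic formalism and reduces the Hodge conjecture for powers to a property which can be checked on a stratification.

\subsection{Kummer motives}
For a complex variety $S$, let $\DM(S)$ be the category of constructible Beilinson motives with coefficients in $\Qb$, see \cite{cd}. We use the six operations, localization, base change and the K\"unneth formula, and their compatibility with the Betti realization \cite{ayoub}. A motive is zero if it is zero at every geometric point, closed or not \cite[Sec.\ 4.3, 14.3]{cd}. We write $\int_Y$ for the functor $p_!$ of a projection $p$ with fibre $Y$. Chow motives are the summands of sums of objects $h(X)(j)[2j]$, where $X$ is smooth projective and $h(X)=\int_X\one$.

The direct image of $\one$ under the $m$-th power map of $\Gm$ splits into eigenmotives indexed by $a\in\frac1m\Z/\Z$. For a unit $f$ on $Y$, denote by $f^a$ the pullback of the $a$-th one along $f$. The usual rules for exponents hold, and $f^a=\one$ for constant $f$. The $m$-th power map induces an automorphism of $\int_{\Gm}\one=\one[-1]\oplus\one(-1)[-2]$, so
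\begin{equation}\label{eq:kummer}
\textstyle\int_{\Gm}x^a=0\qquad\text{for }0\ne a\in\Q/\Z .
\end{equation}
A \emph{Kummer motive} is a finite tensor product $\cL=\prod f_i^{a_i}$. Its \emph{exponent} along a prime divisor $D$ of a partial compactification is $\sum a_i\operatorname{ord}_Df_i\in\Q/\Z$.

\begin{lem}\label{lem:kummer}
Let $\cL$ be a Kummer motive on $Y$.
\begin{enumerate}
\item[(i)] If $\Gm$ acts on $Y$ and the pullback of $\cL$ along the action is $u^c\boxtimes\cL$ with $c\ne0$, then $\int_Y\cL=0$. This holds over any algebraically closed extension of $\C$.
\item[(ii)] Let $j\colon Y\hookrightarrow\overline Y$ be the complement of a normal crossing divisor in a smooth variety. If all exponents of $\cL$ along the boundary are nonzero, then $j_!\cL=j_*\cL$.
\item[(iii)] Let $f\colon Y\to S$ and $f'\colon Y'\to S$ be morphisms, with $Y'$ smooth of dimension $d$, and let $\cL'$ be a Kummer motive on $Y'$. Then
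\[
\textstyle\Hom(f_!\cL,f'_*\cL')=\Hom\big(\int_{Y\times_SY'}\cL\boxtimes\cL'^{-1},\one(-d)[-2d]\big).
\]
For trivial $\cL$ and $\cL'$ this is $\CH_d(Y\times_SY')\otimes\Qb$. If moreover $\dim Y\times_SY'\le d$, the Betti realization is injective on it.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The substitution $(u,y)\mapsto(u,uy)$ and \eqref{eq:kummer} give $\int_{\Gm}\one\otimes\int_Y\cL=0$.

(ii) By \'etale localization and smooth base change, we may take $Y=\Gm^r\subset\A^r$ and $\cL=\prod x_i^{c_i}$ with all $c_i\ne0$. Let $q\colon\A^r\to\A^r$ raise all coordinates to a sufficiently divisible power. Then $j_!\cL$ and $j_!\cL^{-1}$ are eigenmotives of $q_*\one$ for inverse characters. Up to twist and shift, $q_*\one$ is equivariantly Verdier self-dual. So $j_!\cL$ is the dual of $j_!\cL^{-1}$ up to twist and shift, and so is $j_*\cL$.

(iii) The formula follows from adjunction, base change and purity for $Y'$. The same steps compute the group of Betti morphisms as the Borel--Moore homology of $Y\times_SY'$ in degree $2d$. If the dimension is at most $d$, both groups have the $d$-dimensional components as a basis.
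\end{proof}

\subsection{Finite-dimensional motives}
A Chow motive is \emph{finite-dimensional} if it is a sum $M_+\oplus M_-$ with $\Alt^kM_+=0=\Sym^kM_-$ for large $k$. We use the following facts from \cite{kimura,andrekahn}. This class contains the motives of curves and is closed under sums, summands, duals and tensor products. The parts $M_\pm$ are unique up to isomorphism. A finite-dimensional motive with zero realization is zero. It follows that one of rank one is invertible.

Let $\Pic$ be the group of invertible objects of $\DM(\C)$ modulo Tate twists and shifts. If $M_\pm$ has rank $b_\pm$, put
\[
\det M\coloneqq\Alt^{b_+}M_+\otimes(\Sym^{b_-}M_-)^{-1}\in\Pic .
\]
Let $\cF\subseteq\DM(\C)$ be the thick subcategory generated by the finite-dimensional Chow motives.

\begin{lem}\label{lem:weights}
Every Chow motive in $\cF$ is finite-dimensional, and $\det$ extends to a homomorphism $K_0(\cF)\to\Pic$.
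\end{lem}
\begin{proof}
Chow motives form the heart of a weight structure on $\DM(\C)$. By \cite[Thm.\ 4.3.2, Sec.\ 5.2, Thm.\ 5.3.1]{bondarko}, the finite-dimensional ones form the heart of a bounded weight structure on $\cF$, and $K_0(\cF)$ is their split Grothendieck group. Since $\det$ turns sums into products, it extends. Let $M\in\cF$ be a Chow motive. Orthogonality of weights in $\DM(\C)$ shows that $M$ is a retract of its truncations of weight $\le0$ and of weight $\ge0$ in $\cF$. So it lies in the heart of $\cF$.
\end{proof}

If $P\in\cF$ is a shift of a Chow motive, with realization of rank $n$ in degree zero, then $\det P=\Alt^nP$.

\begin{defn}
A variety $Y$ has \emph{property} (D) if $\int_Y\one$ lies in $\cF$ and has trivial determinant.
\end{defn}

If two out of a variety, a closed subvariety and its complement have property (D), so does the third. Tori have it. So do all varieties of dimension at most one, as $\Sym^{2g}h^1(C)$ is a Tate motive for a smooth projective curve $C$ of genus $g$. Hence (D) is a birational invariant of surfaces.

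\begin{lem}\label{lem:hodge}
Let $X$ be a smooth projective variety with property \textup{(D)}. Then its Chow motive with rational coefficients is finite-dimensional. Suppose in addition that $H^*(X,\Q)=A\oplus T$ is an orthogonal sum, where $A$ is spanned by algebraic classes and $T$ lies in the middle degree, which is even. Then $\det T$ is algebraic. If the Hodge group of $T$ is $\mathrm{SO}(T)$, the Hodge conjecture holds for all powers of $X$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:weights}, $h(X)$ is finite-dimensional with coefficients in some number field. Restrict the scalars of $h(X)_\pm$ to $\Q$. The results are killed by a large exterior, respectively symmetric, power, as one checks over $\Qb$. Their sum contains the rational motive of $X$ as a summand.

Under the additional hypothesis $h(X)$ is even, say of rank $b$, and $\Alt^bh(X)\simeq\one(-j)[-2j]$ for some $j$. So the line $\Alt^bH^*(X,\Q)\subseteq H^*(X^b,\Q)$ is spanned by an algebraic class. Contracting it with a basis of $A$ gives a nonzero multiple of $\det T$. The Hodge classes in the tensor algebra of $T$ are the invariants of the Hodge group. For $\mathrm{SO}(T)$ they are spanned by permuted tensor products of $\det T$ and of the intersection form, as in \cite[Sec.\ 2.2]{varesco}. The latter is the class of the diagonal minus an element of $A\otimes A$. We conclude by the K\"unneth formula.
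\end{proof}

\subsection{Gauss and Jacobi motives}
We need a small part of the theory of exponential motives, cf.\ \cite{gpl}. Let $\DM^e(S)$ be the Verdier quotient of $\DM(S\times\A^1)$ by the pullbacks from $S$. These form an ideal for additive $!$-convolution, which therefore gives a tensor product on $\DM^e(S)$. The functors $f^*$ and $f_!$ descend, with base change and the projection formula. For a function $\varphi$ on $S$, let $\exp(\varphi)$ be the constant motive on its graph. Then $\exp(\varphi+\varphi')=\exp(\varphi)\otimes\exp(\varphi')$.

The zero section gives a tensor functor $\DM(S)\to\DM^e(S)$ commuting with $f^*$ and $f_!$, which we omit from the notation. It has the triangulated left inverse
\[
\textstyle\Phi\colon\DM^e(S)\longrightarrow\DM(S),\qquad M\longmapsto\int_{u\in\A^1\setminus\{1\}}M\otimes(1-u)^{1/2},
\]
which is well defined by \eqref{eq:kummer}. So two motives which are isomorphic in $\DM^e(S)$ are isomorphic in $\DM(S)$.

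Put $G(a)\coloneqq\int_{\Gm}u^a\exp(u)[1]$. Let $i$ and $j$ be the inclusions of $\{\varphi=0\}$ and $\{\varphi\ne0\}$ in $S$. Restricting to these two strata, we find
\begin{align}
\textstyle\int_{u\in\A^1}\exp(u\varphi)&=i_*\one(-1)[-2],\label{eq:delta}\\
\textstyle\int_{u\in\Gm}u^a\exp(u\varphi)[1]&=j_!\varphi^{-a}\otimes G(a)\qquad(a\ne0).\label{eq:gamma}
\end{align}
For a formal sum $\mu=\sum n_a[a]\in\Z[\Q/\Z]$, put $|\mu|\coloneqq\sum n_aa\in\Q/\Z$.

\begin{lem}\label{lem:gauss}
Each $G(a)$ is invertible, so that $G(\mu)\coloneqq\bigotimes G(a)^{n_a}$ is defined. If $|\mu|=0$, then $G(\mu)$ comes from an invertible object $J(\mu)\in\cF$, which is a shift of a Chow motive and has its realization in degree zero. If moreover $n_a=n_{-a}$ for all $a$, then $J(\mu)$ is trivial in $\Pic$.
\end{lem}
\begin{proof}
By \eqref{eq:delta}, $G(0)=\one$. For $a,b\ne0$, a change of variables gives
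\[
\textstyle G(a)\otimes G(b)=\int_{s\in\Gm}s^b\int_{u\in\Gm}u^{a+b}\exp(u(1+s))[2].
\]
If $a+b=0$, this is $\one(-1)$ by \eqref{eq:kummer} and \eqref{eq:delta}. Otherwise it is $G(a+b)\otimes\int_{s\ne0,-1}s^b(1+s)^{-a-b}[1]$ by \eqref{eq:gamma}. The last integral is a rank one summand of $h^1$ of a cyclic cover of $\p^1$. This proves the first two assertions. For the third, note that $|\mu|=0$ forces $n_{1/2}$ to be even.
\end{proof}

\section{Hypergeometric motives}\label{sec:hyp}
Here we lift some classical identities for hypergeometric sheaves to motives, and we compute the endomorphisms of their external powers.

\subsection{Convolution identities}
Let $\alpha,\beta\in(\Q/\Z)^n$, with indices read modulo $n$. We call them \emph{disjoint} if $\alpha_i\ne\beta_j$ for all $i,j$. In this case, for $n\geq1$, put
\[
U\coloneqq(\Gm\setminus\{1\})^n,\qquad \cL\coloneqq\prod_{i=1}^nx_i^{\alpha_i}(1-x_i)^{\beta_i-\alpha_i},\qquad H(\alpha,\beta)\coloneqq\varpi_!\cL[n-1],
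\]
where $\varpi\colon U\to\Gm$ is the product of the coordinates. Over $\Gm\setminus\{1\}$, the realization of $H(\alpha,\beta)$ is the irreducible hypergeometric local system of rank $n$ with parameters $\alpha,\beta$, placed in degree zero \cite[Ch.\ 3, Thm.\ 5.3.1]{katz}.

Denote by $*$ the multiplicative $!$-convolution on $\Gm$, and by $\delta$ its unit. Put $E_a\coloneqq x^a\exp(x)[1]$ and $E'_b\coloneqq x^b\exp(-1/x)[1]$. For arbitrary $\alpha,\beta$ and $n\ge0$, let
\[
\Hyp(\alpha,\beta)\coloneqq(E_{\alpha_1}*\dots*E_{\alpha_n}*E'_{\beta_1}*\dots*E'_{\beta_n})[-1]\in\DM^e(\Gm).
\]

\begin{lem}\label{lem:convolution}
\textup{(i)} If $\alpha,\beta$ are disjoint, then $\Hyp(\alpha,\beta)\simeq H(\alpha,\beta)\otimes G(\sum_i[\alpha_i-\beta_i])$. Hence, for any reordering $\beta'$ of $\beta$,
\[
\textstyle H(\alpha,\beta')\simeq H(\alpha,\beta)\otimes J\big(\sum_i[\alpha_i-\beta_i]-\sum_i[\alpha_i-\beta'_i]\big).
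\]
\textup{(ii)} If $\alpha=(\alpha',a)$ and $\beta=(\beta',a)$, there is a distinguished triangle
\[
\textstyle x^a\otimes G\big(\sum_i[\alpha'_i-a]+\sum_i[a-\beta'_i]\big)\longrightarrow\Hyp(\alpha,\beta)\longrightarrow\Hyp(\alpha',\beta')(-1).
\]
\end{lem}
\begin{proof}
We have $E_a*E'_b=x^b\int_{u\in\Gm}u^{a-b}\exp(u(1-1/x))[2]$. For $a\ne b$, formula \eqref{eq:gamma} identifies this with $x^a(1-x)^{b-a}[1]\otimes G(a-b)$, extended by zero at $x=1$. This gives (i). For $a=b$, formula \eqref{eq:delta} gives a triangle $x^a[1]\to E_a*E'_a\to\delta(-1)$. Convolve it with $\Hyp(\alpha',\beta')$ and use $x^a*M=x^a\otimes\int_{\Gm}x^{-a}M$.
\end{proof}

The next lemma is the multiplication formula of Gauss and Hasse--Davenport. The idea of proving it with symmetric products is known, see \cite{terasoma,oy}. For $m\ne0$ put $\theta_m(y)\coloneqq(y/m)^m$ and $\kappa_m\coloneqq\sum_{ma=0}[a]$.

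\begin{lem}\label{lem:HD}
The object $\theta_{m!}E_c\otimes G(\kappa_m)$ is the convolution of the $E_a$ with $ma=c$ if $m>0$, and of the $E'_b$ with $mb=c$ if $m<0$.
\end{lem}
\begin{proof}
Tensoring with $x^a$ is a symmetric monoidal functor for $*$, and $x\mapsto-1/x$ takes $E_{-b}$ to $E'_b$. So we may assume $c=0$ and $m>0$.

We take symmetric powers for the convolution on the group $\Gm\times\A^1$. For a morphism $\phi$ from a curve $Y$ to this group, $\Sym^k(\phi_!\one)$ is the $!$-direct image of $\one$ from $Y^k/\fS_k$. For $Y=\Gm$, the elementary symmetric functions $e_1,\dots,e_k$ identify $Y^k/\fS_k$ with $\A^{k-1}\times\Gm$. For $\phi(x)=(x,x)$ the induced map is $(e_k,e_1)$. So $\Sym^k(E_0[-1])$ vanishes in $\DM^e(\Gm)$ for $k\ge2$, and the same follows for every $E_a$.

Now let $\phi(x)=(x^m,x^m)$, so that $\phi_!\one=\bigoplus_{ma=0}E_a[-1]$. By the vanishing just proved, its $m$-th symmetric power is the convolution of the $m$ summands. On the other hand, Newton's identities give
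\[
x_1^m+\dots+x_m^m=y+Q(e_1,\dots,e_{m-1}),\qquad y\coloneqq(-1)^{m-1}me_m,
\]
and $e_m^m=\theta_m(y)$. Thus the convolution of the $E_a$ is $\theta_{m!}E_0\otimes C$ for some $C\in\DM^e(\C)$. Integrating over $\Gm$ shows that $C=G(\kappa_m)$.
\end{proof}

\subsection{Purity and endomorphisms}

\begin{prop}\label{prop:end}
Let $\alpha,\beta$ be disjoint and $H=H(\alpha,\beta)$. Then $H_t[1-n]$ is a Chow motive for $t\ne1$, and $\End(H^{\boxtimes k})=\Qb$ in $\DM(\Gm^k)$ for every $k\ge1$.
\end{prop}
\begin{proof}
Embed $U$ in $\p^{n-1}\times\Gm$ by $x_i=v_{i+1}/v_i$, where $v_{n+1}=tv_1$ and $t=\varpi(x)$. Then
\[
\cL=t^{\alpha_n}\prod_iv_i^{\alpha_{i-1}-\beta_i}(v_i-v_{i+1})^{\beta_i-\alpha_i}.
\]
At a given point, the indices with $v_i=0$ form a union of maximal cyclic intervals $I\subsetneq\Z/n$. The boundary of $U$ is there a product of linear arrangements. Each $I$ contributes the forms $v_i$ with $i\in I$ and $v_i-v_{i+1}$ with $i,i+1\in I$. Each further difference which vanishes contributes one independent coordinate. So the irreducible flats of codimension at least two are among the subspaces $v_i=\dots=v_j=0$, for proper cyclic intervals $[i,j]$.

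Blowing up these subspaces in order of increasing dimension gives a boundary with normal crossings \cite{dcp}. The exponent of $\cL$ along the divisor attached to $[i,j]$ is $\alpha_{i-1}-\beta_j$, and along $v_i=v_{i+1}$ it is $\beta_i-\alpha_i$. All of these are nonzero. Lemma \ref{lem:kummer}(ii), applied to the $k$-th power of this relative compactification, gives $(\varpi^k)_!\cL^{\boxtimes k}=(\varpi^k)_*\cL^{\boxtimes k}$.

The same description holds in a fibre $t\ne1$, because there the $n$ differences never vanish together. So the two direct images of $\cL|_{\varpi^{-1}(t)}$ to the point agree. They are summands of the two direct images of $\one$ from a smooth variety, so one has weights $\le0$ and the other has weights $\ge0$. Hence $H_t[1-n]$ is a Chow motive.

By Lemma \ref{lem:kummer}(iii),
\[
\textstyle\End(H^{\boxtimes k})=\Hom\big(B^{\otimes k},\one(-nk)[-2nk]\big),\qquad B\coloneqq\int_{U\times_{\Gm}U}\cL\boxtimes\cL^{-1}.
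\]
Here $B$ is the stalk at $1$ of $B_1*\dots*B_n$, where $B_i$ is the following motive on the torus with coordinate $s$:
\[
B_i=s^{\alpha_i}\int_{x\ne0,1,s}\Big(\frac{1-x}{1-x/s}\Big)^{\beta_i-\alpha_i}.
\]
For $s\ne1$, the fraction identifies the domain of integration with $\Gm\setminus\{1,s\}$. So $B_i$ restricts there to $(s^{\alpha_i}\oplus s^{\beta_i})[-1]$, by \eqref{eq:kummer}. Its stalk at $1$ is $\one(-1)[-2]\oplus\one[-1]^2$. Thus there is a morphism $B_i\to\delta(-1)[-2]$ whose cone is an iterated extension of shifts of $\delta$ and of motives $s^a$.

The convolution $s^a*s^b$ is zero or $s^a\otimes\int_{\Gm}\one$. So a convolution of $m\ge1$ such cones involves only twists $(-j)$ with $j\le m-1$. It follows that the cone of $B\to\one(-n)[-2n]$ is built from shifts of $\one(-j)$ with $j<n$. Hence the cone of $B^{\otimes k}\to\one(-nk)[-2nk]$ is built from shifts of $\one(-j)$ with $j<nk$. These have no nonzero morphisms to any shift of $\one(-nk)$, since motivic cohomology vanishes in negative weight. Therefore $\End(H^{\boxtimes k})=\Qb$.
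\end{proof}

\section{Exterior powers of hypergeometric motives}\label{sec:exterior}
The goal of this section is the following theorem.

\begin{thm}\label{thm:exterior}
Let $\alpha,\beta\in(\Q/\Z)^n$ be disjoint, let $H=H(\alpha,\beta)$, and let $t\in\C\setminus\{0,1\}$. Then $\Alt^{n+1}H_t=0$ and, up to twist and shift,
\[
\textstyle\Alt^nH_t\simeq J\big(\sum_{i,j}[\alpha_i-\beta_j]-n\sum_i[\alpha_i-\beta_i]\big).
\]
\end{thm}

\subsection{Periodic difference operators}
Let $M=\C[s^{\pm1}]$ and $z=s^n$, so that $M$ is free of rank $n$ over $\C[z^{\pm1}]$. Submodules will always be taken over the latter ring. Let $\varepsilon\colon M\to\C$ be evaluation at $s=1$. For a submodule $N$, write $N[i,j]$ for its intersection with the span of $s^i,\dots,s^j$.

\begin{defn}
A submodule $N\subseteq M$ of codimension $k$ is \emph{good} if, for every $i\in\Z$, we have $N[i,i+k-1]=0$ and $\varepsilon$ is nonzero on the line $N[i,i+k]$.
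\end{defn}

The good submodules form an open subset $D_k$ of the Quot scheme of length $k$ quotients of $M$. For $N\in D_k$, let $g_i\in N[i,i+k]$ be the element with $\varepsilon(g_i)=1$, and write
\[
g_i=\ell_is^i+\dots+h_{i+k}s^{i+k}.
\]
The extreme coefficients $\ell_i$ and $h_{i+k}$ are nonzero. So the $g_i$ are independent and span a subspace of codimension $k$, which must be $N$. Moreover, $g_{i+n}=zg_i$. One may think of the $g_i$ as the rows of an $n$-periodic difference operator of order $k$ which fixes the constants. We define a Kummer motive on $D_k$ by
\[
\cL_k\coloneqq\prod_{i\in\Z/n}\ell_i^{\alpha_i}h_i^{-\beta_i}.
\]

For any submodule $N$ of codimension $k-1$ and any $t\in\Gm$, consider the linear forms $\xi$ on $N$ with $\xi(zm)=t\xi(m)$. Let $W(N,t)\subseteq\p^{n-1}$ be the open set of those $\xi$, up to scalars, whose kernel is good. We regard $\cL_k$ as a motive on $W(N,t)$.

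Suppose first that $N$ is good, with basis $g_i$. Then $N[i,i+k-1]=\langle g_i\rangle$ and $N[i,i+k]=\langle g_i,g_{i+1}\rangle$. So $\ker\xi$ is good exactly when all $\xi(g_i)$ are nonzero and the ratios $x_i=\xi(g_{i+1})/\xi(g_i)$ differ from $1$. Its basis is then $(g_{i+1}-x_ig_i)/(1-x_i)$, and $t=x_1\cdots x_n$. Hence the variety of nested pairs in $D_{k-1}\times D_k$ is isomorphic to $D_{k-1}\times U$, and on it
\begin{equation}\label{eq:product}
\cL_k=\cL_{k-1}\boxtimes\prod_ix_i^{\alpha_i}(1-x_i)^{\beta_{i+k}-\alpha_i}.
\end{equation}
The other submodules contribute nothing.

\begin{lem}\label{lem:vanishing}
Let $N$ and $t$ be defined over an algebraically closed extension of $\C$. If $N$ has codimension $k-1$ and is not good, then $\int_{W(N,t)}\cL_k=0$.
\end{lem}
\begin{proof}
We may assume that there is a point $\xi_0\in W(N,t)$. Let now $g_i$ denote the basis of $\ker\xi_0$. The space $N[i,i+k-1]$ is nonzero for dimension reasons and meets $\ker\xi_0$ trivially. So it is spanned by an element $u_i$ with $\xi_0(u_i)=1$, and $N[i,i+k]=\langle u_i,g_i\rangle$. With $\sigma_i\coloneqq\varepsilon(u_i)$ we get
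\[
u_i-u_{i+1}=(\sigma_i-\sigma_{i+1})g_i,\qquad u_{i+n}=t^{-1}zu_i,\qquad\sigma_{i+n}=t^{-1}\sigma_i .
\]
Not all $\sigma_i$ are zero, because $u_n\ne u_0$. We have $N[i+1,i+k-1]=\langle u_i\rangle\cap\langle u_{i+1}\rangle$. As $N$ is not good, it follows that $\sigma_i=0$ or $\sigma_i=\sigma_{i+1}$ for some $i$.

A form $\xi$ is given by its values $p_i=\xi(u_i)$ and $q_i=\xi(g_i)$. The only conditions on them are $p_{i+n}=p_i$, $q_{i+n}=tq_i$ and
\begin{equation}\label{eq:pq}
p_i-\sigma_iq_i=p_{i+1}-\sigma_{i+1}q_i .
\end{equation}
Call this common value $r_i$. The kernel of $\xi$ is good exactly when all $p_i$ and $r_i$ are nonzero, and its basis is then
\[
(p_ig_i-q_iu_i)/r_i=(p_{i+1}g_i-q_iu_{i+1})/r_i .
\]
The left side shows the highest coefficient and the right side the lowest. Thus
\[
\cL_k|_{W(N,t)}\simeq\prod_{i\in\Z/n}(p_{i+1}/r_i)^{\alpha_i}(r_i/p_i)^{\beta_{i+k}} .
\]
We now define linear actions of $\Gm$ on the forms $\xi$, making all changes $n$-periodically.

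Suppose that $\sigma_m=\sigma_{m+1}\ne0$ for some $m$. Then $q_m$ is not constrained by \eqref{eq:pq}. Changing only $q_m$, we can scale $r_m$ and fix all $p_i$ and all other $r_i$. Under this action $\cL_k$ transforms with exponent $\beta_{m+k}-\alpha_m\ne0$.

Otherwise there is a maximal interval $[a,b]$ on which $\sigma_i=0$, and it has at most $n-1$ elements. Equation \eqref{eq:pq} gives
\[
r_{a-1}=p_a=r_a=\dots=p_b=r_b .
\]
Scale this common value, and fix the other $p_i$ and all $q_i$ except $q_{a-1}$ and $q_b$. These two are determined by \eqref{eq:pq}, since $\sigma_{a-1}$ and $\sigma_{b+1}$ are nonzero. The other $r_i$ are unchanged. Under this action $\cL_k$ transforms with exponent $\beta_{a-1+k}-\alpha_b\ne0$.

In both cases Lemma \ref{lem:kummer}(i) applies.
\end{proof}

Let $\widetilde D_k$ be the variety of chains of submodules $M=N_0\supset N_1\supset\dots\supset N_k$, where $N_j$ has codimension $j$ and only $N_k$ is required to be good. Let $\pi\colon\widetilde D_k\to D_k$ be the projection, which is proper. Let $\tau\colon\widetilde D_k\to\Gm^k$ record the eigenvalues $t_j$ of $z$ on $N_{j-1}/N_j$.

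\begin{prop}\label{prop:factorization}
Up to shift, $\tau_!\pi^*\cL_k\simeq H^{\boxtimes k}\otimes J(\mu_k)$, where
\[
\mu_k=\sum_{j=1}^k\sum_{i\in\Z/n}\big([\alpha_i-\beta_i]-[\alpha_i-\beta_{i+j}]\big).
\]
\end{prop}
\begin{proof}
By \eqref{eq:product}, the open set where all $N_j$ are good is $U^k$. Up to shift, it contributes the external product of the motives $H(\alpha,(\beta_{i+j})_i)$ for $j=1,\dots,k$. By Lemma \ref{lem:convolution}(i), this is the stated motive.

Stratify the complement by the largest $j$ for which $N_j$ is not good. Again by \eqref{eq:product}, such a stratum is a product $Y_j\times U^{k-j-1}$, where $Y_j$ parametrizes $(N_1,\dots,N_{j+1})$, and $\cL_k$ is the external product of $\cL_{j+1}$ with a Kummer motive. The $!$-direct image of $\cL_{j+1}$ under $(N_1,\dots,N_{j+1})\mapsto(N_1,\dots,N_j,t_{j+1})$ vanishes at all geometric points, by Lemma \ref{lem:vanishing}. So the stratum contributes zero.
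\end{proof}

\subsection{The Springer action}
Let $\widetilde{\mathrm{GL}}_k$ be the variety of invertible matrices together with an invariant complete flag. Its eigenvalue map to $\Gm^k$ is smooth. We use three standard facts about its projection to $\mathrm{GL}_k$, see \cite{bm}.
\begin{enumerate}
\item[(S1)] The fibre square of $\widetilde{\mathrm{GL}}_k$ over $\mathrm{GL}_k$ has dimension $k^2$, and the part with a repeated eigenvalue has smaller dimension.
\item[(S2)] The fibre of the eigenvalue map over $(t,\dots,t)$ has the same dimension as its own fibre square over $\mathrm{GL}_k$.
\item[(S3)] Where the eigenvalues are distinct, $\fS_k$ acts by reordering them. This action extends uniquely to the derived direct image of the constant sheaf. For a matrix with a single eigenvalue, the sign character occurs in the stalk once if the matrix is scalar, and not at all otherwise.
\end{enumerate}
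The variety of submodules $N\in D_k$ with a basis of $M/N$ is open in $\mathrm{GL}_k\times(\C^k)^n$: one records the matrix of $z$ and the images of $s,\dots,s^n$. Over it, $\pi$ is the pullback of $\widetilde{\mathrm{GL}}_k\to\mathrm{GL}_k$ along a smooth morphism. So $\widetilde D_k$ is smooth of dimension $nk$, the map $\tau$ is smooth, and the analogues of (S1)--(S3) hold for $\pi$.

\begin{proof}[Proof of Theorem \ref{thm:exterior}]
Let $P\coloneqq(\pi,\tau)_*\one\in\DM(D_k\times\Gm^k)$, and let $\fS_k$ permute the coordinates of $\Gm^k$. Over the open set where the $t_j$ are distinct, $(\pi,\tau)$ is a closed embedding with $\fS_k$-stable image. This gives isomorphisms $P\to w_*P$ there, for $w\in\fS_k$, which satisfy the cocycle condition. By Lemma \ref{lem:kummer}(iii) and (S1), the group $\Hom(P,w_*P)$ has as a basis the $nk$-dimensional components of a closed subset of $\widetilde D_k\times_{D_k}\widetilde D_k$, and all these components meet the open set. So restriction to the open set is bijective on these groups. The isomorphisms and their cocycle condition therefore extend to $D_k\times\Gm^k$.

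It follows that $\tau_!\pi^*\cL_k=\int_{D_k}P\otimes\cL_k$ is $\fS_k$-equivariant. Proposition \ref{prop:factorization} gives it a second equivariant structure, which permutes the factors of $H^{\boxtimes k}$. By Proposition \ref{prop:end} its automorphisms are scalars. So the two structures differ by a character of $\fS_k$.

Let $P_t\in\DM(D_k)$ be the restriction of $P$ to the fixed point $(t,\dots,t)$, and let $P_t^-$ be the summand on which $\fS_k$ acts by the sign. We have shown that, up to shift,
\begin{equation}\label{eq:sign}
\textstyle\int_{D_k}P_t^-\otimes\cL_k\ \simeq\ \Alt^kH_t\otimes J(\mu_k)\quad\text{or}\quad\Sym^kH_t\otimes J(\mu_k).
\end{equation}
Let $\Sigma\subseteq D_k$ be the closed set of submodules containing $(z-t)M$. By (S3), the realization of $P_t^-$ vanishes on $D_k\setminus\Sigma$. By (S2) and Lemma \ref{lem:kummer}(iii), the realization is injective on the endomorphisms of $P_t|_{D_k\setminus\Sigma}$. So the sign projector is zero there, and the motive $P_t^-$ is supported on $\Sigma$.

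The submodule $(z-t)M$ has codimension $n$. For $k=n+1$, the set $\Sigma$ is therefore empty and \eqref{eq:sign} is zero. As $\Sym^{n+1}H_t$ has nonzero realization, we get $\Alt^{n+1}H_t=0$.

For $k=n$, the set $\Sigma$ consists of the one point $(z-t)M$, which is good because $t\ne1$. The stalk of $P_t^-$ there is a rank one summand of the motive of the flag variety, hence a Tate motive. For $n\ge2$ the rank of $\Sym^nH_t$ exceeds one, and for $n=1$ the two cases of \eqref{eq:sign} coincide. So $\Alt^nH_t\simeq J(-\mu_n)$ up to twist and shift, which is the stated formula.
\end{proof}

The determinant formula extends to parameters which are not disjoint.

\begin{cor}\label{cor:det}
Let $\alpha,\beta\in(\Q/\Z)^n$ be arbitrary, let $t\ne0,1$, and let $\mu\in\Z[\Q/\Z]$ satisfy $|\mu|=\sum_i(\beta_i-\alpha_i)$. Then $\Phi(\Hyp(\alpha,\beta)_t\otimes G(\mu))$ lies in $\cF$ and has determinant $J(n\mu+\sum_{i,j}[\alpha_i-\beta_j])$.
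\end{cor}
\begin{proof}
For $n=0$ the motive is zero. If $\alpha,\beta$ are disjoint, it is $H_t\otimes J(\mu+\sum_i[\alpha_i-\beta_i])$, and the claim follows from Proposition \ref{prop:end} and Theorem \ref{thm:exterior}. Otherwise we use Lemma \ref{lem:convolution}(ii) and induction on $n$. The first term of that triangle contributes $J(\mu+\sum_i[\alpha'_i-a]+\sum_i[a-\beta'_i])$. Since $G(0)=\one$, this is the ratio of the formulas for $(\alpha,\beta)$ and $(\alpha',\beta')$.
\end{proof}

\section{Families of K3 surfaces of small Picard number}\label{sec:families}
We now deduce the main theorem, and then we compute the Hodge groups in the pencils from the introduction.

\begin{thm}\label{thm:toric}
The zero locus $Z$ of a hypergeometric polynomial $f$ on a torus $\mathbb T$ has property \textup{(D)}.
\end{thm}
\begin{proof}
Write $f=\sum_{i=1}^la_ix^{m_i}$. By \eqref{eq:delta}, there is a distinguished triangle
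\begin{equation}\label{eq:cayley}
\textstyle\int_{\Gm\times\mathbb T}\exp(uf)\longrightarrow\int_Z\one(-1)[-2]\longrightarrow\int_{\mathbb T}\one .
\end{equation}
It suffices to show that $\Phi$ takes the first term to an object of $\cF$ with trivial determinant.

Let $Y\subseteq\Gm^l$ be the image of the map $y_i=a_iux^{m_i}$. Up to translation, $\Gm\times\mathbb T\to Y$ is a surjective homomorphism of tori, so it is a projection followed by an isogeny. The first term of \eqref{eq:cayley} is therefore a sum of Tate twists and shifts of
\[
\textstyle\bigoplus_{c\in C}I_c,\qquad I_c\coloneqq\int_Y\prod_iy_i^{c_i}\exp(y_1+\dots+y_l)[l-1].
\]
Here $C$ is the finite group of Kummer motives on $Y$ which become trivial on $\Gm\times\mathbb T$, and we represent its elements by vectors $c\in(\Q/\Z)^l$. Triviality along the $u$-line means that $\sum c_i=0$.

If $f$ has no relation, then $Y=\Gm^l$ and $I_c[1]=J(\sum_i[c_i])$. The product over $c\in C$ is trivial in $\Pic$ by Lemma \ref{lem:gauss}, as $C=-C$.

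Otherwise let $\gamma$ generate the relations. It is primitive, so $Y$ is given by $\prod_{\gamma_i\ne0}\theta_{\gamma_i}(y_i)=t(f)$, and $c$ is well defined modulo $(\Q/\Z)\gamma$. Let $\alpha$ list the solutions of $\gamma_ia=c_i$ for all $i$ with $\gamma_i>0$, and let $\beta$ list those for $\gamma_i<0$. Both lists have length $n=\frac12\sum|\gamma_i|$. Lemma \ref{lem:HD} gives
\begin{equation}\label{eq:Ic}
I_c\simeq\Hyp(\alpha,\beta)_{t(f)}\otimes G(\mu),\qquad\mu=\sum_{\gamma_i=0}[c_i]-\sum_{\gamma_i\ne0}\kappa_{\gamma_i}.
\end{equation}
For $m>0$ the solutions of $ma=c_i$ add up to $c_i+|\kappa_m|$, and for $m<0$ their negatives do. Hence $|\mu|+\sum(\alpha_i-\beta_i)=\sum c_i=0$. By Corollary \ref{cor:det}, $\Phi(I_c)$ lies in $\cF$ and has determinant $J(\nu_c)$, where $\nu_c=n\mu+\sum_{i,j}[\alpha_i-\beta_j]$.

Changing the representative of $c$ translates $\alpha$ and $\beta$ by the same amount, so it does not change $\nu_c$. Replacing $c$ by $-c$ replaces each symbol $[a]$ in $\nu_c$ by $[-a]$. So $\sum_c\nu_c$ is symmetric, and $J(\sum_c\nu_c)$ is trivial in $\Pic$ by Lemma \ref{lem:gauss}.
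\end{proof}

\begin{cor}\label{cor:projective}
A smooth hypersurface in projective space with a hypergeometric equation has property \textup{(D)}. In particular, its Chow motive is finite-dimensional.
\end{cor}
\begin{proof}
Intersect it with the orbits of the diagonal torus. On each orbit, the equation is obtained by deleting some terms and dehomogenizing, so it is zero or hypergeometric. Apply Theorem \ref{thm:toric} and Lemma \ref{lem:hodge}.
\end{proof}

\begin{thm}\label{thm:K3}
Let $X$ be a projective K3 surface such that $T(X)$ is Hodge isometric to $T(X')$, where $X'$ is a K3 surface birational to the zero locus of a hypergeometric polynomial in $\Gm^3$. Then $\det T(X)$ is algebraic, and the Chow motive of $X$ is finite-dimensional. If the endomorphism field $E$ of $X$ is $\Q$ or a CM field, the Hodge conjecture holds for all powers of $X$.
\end{thm}
\begin{proof}
By Theorem \ref{thm:toric} and birational invariance, $X'$ has property (D). Witt's theorem extends the isometry to $H^2(X,\Q)\simeq H^2(X',\Q)$, and projective K3 surfaces related by such a Hodge isometry have isomorphic Chow motives \cite[Thm.\ 0.2]{huybrechts}. So $X$ has property (D), and Lemma \ref{lem:hodge} applies with $T=T(X)$. If $E=\Q$, the Hodge group is $\mathrm{SO}(T(X))$ by \cite{zarhin}, and the lemma gives the Hodge conjecture. The CM case is the result of \cite{buskin,mari} quoted in the introduction.
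\end{proof}

To find surfaces with $E=\Q$, we use the following results of Beukers and Heckman \cite[Thm.\ 5.3, 5.8, 6.5]{bh}. Consider a hypergeometric local system of rank $r$ with disjoint parameters in $\Q/\Z$, and suppose that no nonzero translation preserves both lists of parameters. Then the normal subgroup generated by the monodromy around $1$ acts irreducibly. Moreover, the monodromy group is finite, or its Zariski closure contains $\mathrm{SL}_r$, $\mathrm{Sp}_r$ or $\mathrm{SO}_r$.

\begin{lem}\label{lem:monodromy}
Suppose that the relations of $f$ are generated by a vector $\gamma$ with no zero entry and no two opposite entries. Let $r$ be the degree of the rational function
\[
R_\gamma(v)\coloneqq\prod_{\gamma_i>0}(v^{\gamma_i}-1)\Big/\prod_{\gamma_i<0}(v^{-\gamma_i}-1).
\]
Let $Z_\lambda$ be the zero locus obtained by multiplying one coefficient of $f$ by $\lambda$. Over a dense open subset of the $\lambda$-line, the local system $H^*_c(Z_\lambda,\C)$ has an irreducible subquotient $V$ of rank $r$. Its monodromy group is finite, or its Zariski closure contains $\mathrm{SL}_r$, $\mathrm{Sp}_r$ or $\mathrm{SO}_r$.
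\end{lem}
\begin{proof}
The triangle \eqref{eq:cayley} exists over the torus with coordinate $\lambda$. Up to twist and shift, its first term has the summand \eqref{eq:Ic} with $c=0$, where $t(f)$ is now a constant times a nonzero power of $\lambda$. Cancel the common parameters by Lemma \ref{lem:convolution}, apply $\Phi$, and take realizations. This exhibits the pullback $V$ of the hypergeometric local system whose parameters correspond to the zeros and poles of $R_\gamma$.

Suppose that a translation of order $m>1$ preserves both lists. Then $R_\gamma$ is a function of $v^m$, and so a product of powers of polynomials $v^{mj}-1$. The polynomials $v^j-1$ are multiplicatively independent, and no two entries of $\gamma$ cancel. So $m$ divides all $\gamma_i$, which is absurd. Hence the results quoted above apply. The monodromy group of $V$ has finite index in the hypergeometric group and contains the normal subgroup generated by the monodromy around $1$. So $V$ is irreducible and nonconstant, with monodromy as stated. As the last term of \eqref{eq:cayley} is constant, $V$ is a subquotient of $H^*_c(Z_\lambda,\C)$.
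\end{proof}

The two examples below use two standard facts about a polarized variation of Hodge structure over an algebraic curve. If its monodromy is finite, its period map is constant, by the theorem of the fixed part. The Hodge group of a very general fibre contains the identity component of the Zariski closure of the monodromy group \cite[Prop.\ 7.5]{deligne}.

\begin{exmp}[\textit{Quartic surfaces and other hypersurfaces}]\label{ex:klein}
Let $n\ge2$ be even and $d\ge3$, with $(n,d)\ne(2,3)$. Put $q=d-1$ and $N=q^{n+1}+1$. Let $X_\lambda\subset\p^{n+1}$ be given by
\[
x_0^d+x_1^qx_2+x_2^qx_3+\dots+x_{n+1}^qx_1+\lambda x_0x_1^q=0 .
\]
Pencils of cubic fourfolds of this kind appear in \cite{rrv}. The member $X_0$ is smooth, being a cyclic cover of $\p^n$ branched along a Klein hypersurface. For $\lambda\ne0$, the relations are generated by
\[
\gamma=(-N/d,\,-q^{n+1},\,q^n,\,\dots,\,q^2,\,-q,\,N),
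\]
so the equation is hypergeometric for all but finitely many $\lambda$. The function $R_\gamma$ is the quotient of the two polynomials
\[
\frac{v^N-1}{v^{N/d}-1}\qquad\text{and}\qquad(v^q-1)\prod_{j=1}^{n/2}\frac{v^{q^{2j+1}}-1}{v^{q^{2j}}-1}.
\]
They are coprime, since $N$ is prime to $q$ and the first does not vanish at $1$. So $r=qN/d=(q^{n+2}+q)/d$, which is the dimension of $H^n_{\mathrm{prim}}(X_\lambda)$.

On each torus orbit in a coordinate hyperplane, one of the monomials vanishes. The remaining ones have no relation, so $\lambda$ can be scaled away after extracting a root of it. Hence the irreducible subquotients of the cohomology of $X_\lambda\setminus Z_\lambda$ have rank one. It follows that the local system $V$ of Lemma \ref{lem:monodromy} is all of $H^n_{\mathrm{prim}}(X_\lambda,\C)$.

The monomial $x_0x_1^q$ is nonzero in the Jacobian ring of $X_0$. Indeed, this ring is the tensor product of $\C[x_0]/(x_0^q)$ with the Jacobian ring of the Klein form, whose partial derivatives are binomials of degree $q$ with pairwise distinct monomials. The infinitesimal Torelli theorem holds for smooth hypersurfaces of degree at least three other than cubic surfaces \cite[Sec.\ 6.3]{voisin}. So the period map is not constant, and the monodromy is infinite. As it preserves the intersection form, the identity component of its closure is $\mathrm{SO}_r$.

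Thus the very general $X_\lambda$ has Hodge group $\mathrm{SO}(H^n_{\mathrm{prim}})$. By Corollary \ref{cor:projective} and Lemma \ref{lem:hodge}, the Hodge conjecture holds for all its powers. For $(n,d)=(2,4)$, it is a K3 surface of Picard number one with $E=\Q$.

For $n=2$ and $d\ge5$, we have $h^{2,0}\ge2$, so the Lie algebra of the Hodge group has a nonzero part of type $(2,-2)$. For motives of abelian type, only the types $(1,-1)$, $(0,0)$ and $(-1,1)$ occur \cite[Sec.\ 7]{deligne}. So the finite-dimensional motive $h(X_\lambda)$ is not of abelian type.
\end{exmp}

\begin{exmp}[\textit{Elliptic K3 surfaces}]\label{ex:elliptic}
Let $p\in\{7,11\}$ and $1\le b<p$, and put $m=p-b$. For $\lambda\ne0$, let $X_\lambda$ be the minimal elliptic surface
\[
y^2+xy=x^3+w(s),\qquad w(s)=s^p+\lambda s^b .
\]
It has $c_4=1$ and discriminant $-w(1+432w)$, and it is a K3 surface because $6<p\le12$. The fibre over $0$ has type $\mathrm I_b$. The fibre over $\infty$ has type $\mathrm{II}$ if $p=11$ and type $\mathrm{II}^*$ if $p=7$. The zero section and the components of these fibres span a subspace of dimension $\rho=23-2p+b$ of the N\'eron--Severi space. Let $T_\lambda$ be its orthogonal complement in $H^2(X_\lambda,\Q)$.

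The relations among $y^2,xy,x^3,s^p,s^b$ are generated by $\gamma=(3m,-6m,2m,-b,p)$. So the equation is hypergeometric for all but finitely many $\lambda$. No two entries of $\gamma$ are opposite, and in lowest terms
\[
R_\gamma(v)=\frac{(v^m-1)(1+v+\dots+v^{p-1})}{(v^{2m}-v^m+1)(1+v+\dots+v^{b-1})}.
\]
Hence $r=2p-b-1=\dim T_\lambda$.

For general $\lambda$, the complement of $Z_\lambda$ in $X_\lambda$ consists of the zero section, the fibres over $0$ and $\infty$, and the curves $x=0$ and $y=0$. The last two become constant after extracting a root of $\lambda$, and the monodromy permutes the components of the two fibres at most by an involution. So this complement contributes only subquotients of rank one, and $V=T_\lambda\otimes\C$.

The nonzero critical values of $w$ move with $\lambda$, and with them the branch points of the $j$-map. A K3 surface has only countably many elliptic fibrations, so the family is not isotrivial. By the Torelli theorem its period map is not constant. As before, the Hodge group of $T_\lambda$ is $\mathrm{SO}(T_\lambda)$ for very general $\lambda$. Since $r\ge7$, we get $T(X_\lambda)=T_\lambda$ and $E=\Q$.

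The Picard number is therefore $b+1$ for $p=11$ and $b+9$ for $p=7$, which covers all values from $2$ to $15$. By Theorem \ref{thm:K3}, the Hodge conjecture holds for all powers of these surfaces. This completes the proof of Theorem \ref{intro:pencils}.
\end{exmp}

\end{document}
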